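\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}[1]{\mathcal{M}^{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\mean}{\mathfrak{m}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem{deft}{Definition}

\begin{document}

\title[Defocusing blow-up in a modulation space]{Blow-up in the modulation space $\M{\infty,1}$ for the defocusing cubic Schr\"odinger equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q55; Secondary 35B44, 42B35}
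\keywords{Modulation space, nonlinear Schr\"odinger equation, non-decaying data, blow-up, four-wave resonance}

\begin{abstract}
We construct a solution of the defocusing cubic Schr\"odinger equation on $\R^2$ that starts in the modulation space $\M{\infty,1}$ and blows up in finite time. The equation is mass-critical and energy-subcritical, the initial norm may be arbitrarily small, and even the mass in unit balls becomes unbounded. Together with a recent theorem of Klaus, this shows that the defocusing cubic equation is globally well posed in $\M{\infty,1}(\R^d)$ if and only if $d=1$.
\end{abstract}

\maketitle

\section{Introduction and Motivation}

The defocusing cubic Schr\"odinger equation on $\R^d$ is
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^2u .
\end{equation}
Its linear part is solved by the unimodular Fourier multiplier $e^{-it|\xi|^2}$. This multiplier is unbounded on $L^\infty$, so waves that do not decay at infinity call for a different function space. Fix a radial $\varphi\in C_c^\infty(\R^d)$ with $\varphi\ge0$ and $\int\varphi=1$, and put $\square_\xi=\varphi(D-\xi)$, where $D=-i\nabla$. The modulation space $\M{\infty,1}$, or Sj\"ostrand class, is defined by the norm
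$$
\|f\|=\int_{\R^d}\sup_x|\square_\xi f(x)|\,d\xi .
$$
It is an algebra of bounded, uniformly continuous functions. It contains all absolutely convergent sums of plane waves, and all functions with $d+1$ bounded derivatives \cite{Gr}.

B\'enyi, Gr\"ochenig, Okoudjou and Rogers \cite{BGOR} proved that $e^{it\Delta}$ is bounded on every modulation space; see also \cite{WZG}. They interpreted this as a conservation law for phase-space concentration. It implies that \eqref{nls} is locally well posed in $\M{p,1}$ for $1\le p\le\infty$ \cite{BO}. The basic question left by these papers is whether the nonlinear flow also preserves the space for all time. The large data problem in modulation spaces is raised in \cite[Section 7]{RSW}, and the problem for bounded data in \cite{DSS}.

On the line the answer is now known. Using complete integrability, Klaus \cite{Kl} proved that every datum in $\M{\infty,1}(\R)$ generates a unique solution of \eqref{nls} in $C(\R;\M{\infty,1})$, with locally Lipschitz dependence. Kotani, Wang, Xu and Zhang \cite{KWXZ} treated both signs of the nonlinearity for smoother data.

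There are good reasons to expect the same in the plane. There \eqref{nls} is mass-critical, all $L^2$ solutions are global and scatter \cite{Do}, and periodic solutions of finite energy are global \cite{Bou}. The blow-up constructions for defocusing equations in \cite{MRRS,BCGS} require an energy-supercritical power. Our main result shows that this expectation is false.

\begin{thm}\label{main}
There is a solution $u\in C([0,1);\M{\infty,1}(\R^2))$ of \eqref{nls} such that
$$
\lim_{t\uparrow1}\ \sup_{x_0\in\R^2}\int_{|x-x_0|\le1}|u(t,x)|^2\,dx=\infty .
$$
In particular, $\|u(t)\|_{L^\infty}\to\infty$. The blow-up takes place at spatial infinity: $u$ extends continuously to $[0,1]\times\R^2$.
\end{thm}

\begin{cor}\label{dich}
(a) If $d\ge2$, every neighborhood of $0$ in $\M{\infty,1}(\R^d)$ contains a datum for which the solution of \eqref{nls} blows up in $L^\infty$ in finite time.

(b) Equation \eqref{nls} is globally well posed in $\M{\infty,1}(\R^d)$ if and only if $d=1$.
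\end{cor}

The proof builds a structure that reproduces itself at a much higher frequency, at an arbitrarily small cost in the initial norm. We call this structure a \emph{source}. It consists of a strong wave and a weak wave that interfere in a narrow strip. One cycle has three stages.
\begin{enumerate}
\item A weak packet travels along the strip at a very high speed. It sees the interference pattern as a grating, and part of it becomes strong.
\item Inside the packet, repeated four-wave mixing produces stripes of amplitude $B$ and relative width $W$. The mean mass $B^2W$ is small, but $B^4W$ is as large as we please.
\item Two packets with perpendicular stripes collide. They amplify a diagonal wave at the exponential rate $(B^4W)^{1/2}$, and this wave forms the next source.
\end{enumerate}
Because $B^4W$ is unlimited, it compensates for all other losses in the cycle. Thus only the second stage needs quantitative estimates. Its main difficulty is that a strong wave detunes itself from the resonance that feeds it. We keep the wave in phase by following a hyperbolic orbit.

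Several ingredients are borrowed. The averaging in Section 2 is a form of multiphase geometric optics, as in Carles, Dumas and Sparber \cite{CDS}. Generic chains of resonant rectangles go back to \cite{CKSTT}. Lemma \ref{bony} adapts Bony's argument \cite{Bony} for discrete velocity models. Driving a nonlinear oscillator by a chirp is known in physics as autoresonance \cite{FF}.

Section 2 fixes the notation and introduces a system that describes widely separated frequency clusters. Section 3 treats the compression of stripes in one dimension. In Section 4 we define sources and show that they reproduce. Section 5 contains the proofs of Theorem \ref{main} and Corollary \ref{dich}.

\section{Modulation Spaces and Frequency Clusters}

\subsection{General notation}
From now on $d=2$, and all times lie in $[0,1]$. We work with families $f_\omega(x)$ indexed by a compact set, and take the supremum over the parameters inside the norm:
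$$
\|f\|=\int\sup_{\omega,x}|\square_\xi f_\omega(x)|\,d\xi .
$$
If one parameter is the time $t\in I$, we write $\|f\|_I$. The norm is invariant under rotations, modulations, and translations that may depend on the parameters. The standard estimates
\begin{equation}\label{basic}
\sup|f|\le\|f\|,\qquad \|fg\|\lesssim\|f\|\,\|g\|,\qquad
\|\square_\xi e^{it\Delta}f\|_{L^\infty}\lesssim\|\square_\xi f\|_{L^\infty}\quad(|t|\le1)
\end{equation}
hold for families. The first two follow from $f=\int\square_\xi f\,d\xi$. The third is the estimate behind the multiplier theorem of \cite{BGOR}, and it reduces to $\xi=0$ by Galilean invariance.

Let $\cA$ be the closure of the finite sums $\sum a_m(\omega)e^{im\cdot x}$ with $m\in\R^2$ and continuous $a_m$. An element $f\in\cA$ has a mean $\mean f$ and Fourier coefficients $\hat f(m)$. Its average along lines with direction $v$ is denoted by $\langle f\rangle_v$, with $\langle f\rangle_0=f$. This average keeps the frequencies $m\perp v$ and does not increase the norm.

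\subsection{The cluster system}
Let $\Lambda=1000$ and $\T=\R^2/\Lambda\Z^2$. Consider $U=(U_k)_{k\in\Q^2}$, where each \emph{cluster} $U_k(t,X,x)$ belongs to $\cA$ and $X\in\T$ is one of the parameters. Put $\|U\|=\sum_k\|U_k\|$. We call $U$ a \emph{polynomial} if it has finitely many clusters, each a trigonometric polynomial in $(X,x)$. Polynomials are dense. For a polynomial $Z$ and a large number $K$, define
$$
E_KZ(t,x)=\sum_kZ_k(t,x/K,x-2Kkt)\,e^{i(Kk\cdot x-K^2|k|^2t)} .
$$
As $K\to\infty$, equation \eqref{nls} leads to
\begin{equation}\label{S}
i(\partial_t+2k\cdot\nabla_X)U_k+\Delta_xU_k=\cN_k(U).
\end{equation}
Here $\cN_k(U)$ is the sum, over $k_1-k_2+k_3=k$ with $(k_1-k)\perp(k_3-k)$, of the mean over $r\in\R$ of
$$
U_{k_1}\big(x-r(k_1-k)\big)\,\overline{U_{k_2}\big(x-r(k_2-k)\big)}\,U_{k_3}\big(x-r(k_3-k)\big).
$$
The terms with $k_1=k$ or $k_3=k$ add up to
\begin{equation}\label{triv}
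\Big(|U_k|^2+2\sum_{k'\ne k}\langle|U_{k'}|^2\rangle_{k'-k}\Big)U_k .
\end{equation}
Every other term involves three different clusters, which together with $k$ form a rectangle. Where only \eqref{triv} is present, $\mean|U_k|^2$ is constant along the characteristics $X+2kt$.

Solutions are understood in the Duhamel sense. If $S(t)$ is the linear flow of \eqref{S}, the \emph{residual} of $Z$ based at $t_0$ is
$$
\cR Z(t)=Z(t)-S(t-t_0)Z(t_0)+i\int_{t_0}^tS(t-t')\cN(Z(t'))\,dt' .
$$

\begin{lemma}\label{stab}
Let $t_0\in I$ and $\|Z\|_I\le M$. If $\|\cR Z\|_I$ is small enough in terms of $M$, then the solution of \eqref{S} with $U(t_0)=Z(t_0)$ exists on $I$, and $\|U-Z\|_I\le C(M)\|\cR Z\|_I$. The same holds for \eqref{nls}.
\end{lemma}

\begin{proof}
By \eqref{basic}, $\cN$ is a bounded trilinear map, and the Duhamel integral over an interval $J$ has norm $O(|J|)$. Apply the contraction principle to $U-Z$ on consecutive intervals of length $c(1+M)^{-2}$. Equation \eqref{nls} is the case of a single cluster that does not depend on $X$.
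\end{proof}

The same iteration controls supports in $X$. Suppose that closed sets $Q_k(t)\subset\T$ move with velocity $2k$, and that
\begin{equation}\label{supp}
Q_{k_1}\cap Q_{k_2}\cap Q_{k_3}\subset Q_k\quad\text{for every rectangle }k,k_1,k_2,k_3 .
\end{equation}
If each $U_k$ is supported in $Q_k$ at one time, then this is so at all times.

\begin{lemma}\label{real}
Let $U$ be a family of solutions of \eqref{S} on $[0,1]$. For large $K$ there are families $u_K\in\cA$ of solutions of \eqref{nls} on $[0,1]$ such that
\begin{equation}\label{appr}
\limsup_{K\to\infty}\|u_K-E_KZ\|\le\|U-Z\|\quad\text{for every polynomial }Z.
\end{equation}
If $U$ vanishes when a parameter $s$ is $0$, so does $u_K$. Moreover, the following hold uniformly in the parameters.

(a) $\limsup\|u_K\|_I\le\|U\|_I$ for every closed interval $I$.

(b) If $U_k(t,0,\cdot)=0$ for $k\neq0$, then $u_K(t,x)\to U_0(t,0,x)$ locally uniformly.

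(c) The average of $|u_K(t)|^2$ over the ball $B(KX,R)$ tends to $\sum_k\mean|U_k(t,X)|^2$ when first $K\to\infty$ and then $R\to\infty$.
\end{lemma}

\begin{proof}
The map $E_K$ sends the monomial $e^{i(m\cdot x+l\cdot X)}$ in cluster $k$ to a wave of frequency $Kk+m+l/K$. Since $\varphi$ is smooth, $\limsup\|E_KZ\|_I\le\|Z\|_I$ for polynomials. The expansion
$$
|Kk+m+l/K|^2=K^2|k|^2+2Kk\cdot m+(|m|^2+2k\cdot l)+O(1/K)
$$
shows that $E_K$ intertwines the two linear flows up to $o(1)$.

In the Duhamel integral, a cubic monomial carries the extra factor $e^{-it(K^2\Omega_1+2K\Omega_2)}$, where
\begin{align*}
\Omega_1&=|k_1|^2-|k_2|^2+|k_3|^2-|k|^2,\\
\Omega_2&=(k_1-k)\cdot m_1-(k_2-k)\cdot m_2+(k_3-k)\cdot m_3 .
\end{align*}
The monomials with $\Omega_1=\Omega_2=0$ are exactly those kept by $\cN$. The others contribute $o(1)$ by the Riemann--Lebesgue lemma. Hence the residual of $E_KZ$ for \eqref{nls} is $E_K\cR Z+o(1)$.

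Now let $Z\to U$, apply Lemma \ref{stab}, and take a diagonal sequence. If $U=0$ at $s=0$, first replace $Z$ by $Z-Z|_{s=0}$. This proves \eqref{appr}. Statements (a)--(c) follow by checking them on polynomials.
\end{proof}

We say that $u_K$ \emph{realizes} $U$.

\section{Phase Locking and the Compression of Stripes}

\subsection{A transport system}
We consider finitely many waves $a_i(t,y)$, $y\in\R$, with velocities $\lambda_i$. Their names are
$$
f=\sigma_0,\quad q,\qquad\text{and}\qquad \beta_n,\ \sigma_n,\ \sigma_n'\quad(1\le n\le\nu).
$$
The $n$th \emph{quartet} consists of the two pairs $\{\sigma_{n-1},\beta_n\}$ and $\{\sigma_n,\sigma_n'\}$. Members of different pairs of a quartet are called \emph{adjacent}. We assume that the two pairs have the same sum of velocities, and that adjacent waves have different velocities. The equations are
\begin{equation}\label{Tr}
i(\partial_t+\lambda_i\partial_y)a_i=(V+2\rho-|a_i|^2)a_i+F_i,\qquad\rho=\sum_i|a_i|^2 .
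\end{equation}
Each quartet $\{a_i,a_j\},\{a_k,a_l\}$ contributes $2a_ka_l\overline{a_j}$ to $F_i$. In addition, $F_f$ contains $gq$, and $F_q=\bar gf$. The coefficients $V(t,y)\in\R$ and $g(t,y)\in\mathbb C$ are smooth and bounded.

A quartet is inactive unless three of its waves overlap. Where all quartets are inactive and $g=0$, the moduli are simply transported, and only the phases interact.

\begin{lemma}\label{bony}
(a) For smooth compactly supported data, \eqref{Tr} has a smooth solution on $[0,1]$. It depends continuously on the data and the velocities.

(b) Let $a$ be a bounded, compactly supported solution, possibly discontinuous. The solutions with mollified data are uniformly bounded and converge to $a$ in $C([0,1];L^1)$.
\end{lemma}

\begin{proof}
(a) It suffices to bound a solution on $[0,T)$ in $L^\infty$. Put $j=\sum\lambda_i|a_i|^2$ and $e=\sum\lambda_i^2|a_i|^2$. Then $\rho_t+j_y=0$ and $j_t+e_y=O(\rho)$. Therefore
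$$
\frac d{dt}\iint_{y<y'}\rho(y)j(y')\,dy\,dy'=\sum_{i<k}(\lambda_i-\lambda_k)^2\int|a_i|^2|a_k|^2\,dy+O(1).
$$
The functional on the left is bounded. Hence $H_k=(\partial_t+\lambda_k\partial_y)|a_k|^2$ is integrable on $[0,T)\times\R$.

Let $a_k$ be adjacent to $a_i$, and let $t_0<T-\eta$. Along any characteristic of $a_i$,
$$
\int_{T-\eta}^T|a_k|^2\,dt\le\eta\sup|a_k(t_0)|^2+\frac1{|\lambda_i-\lambda_k|}\int_{t_0}^T\!\!\int|H_k|\,dy\,dt .
$$
This is uniformly small if we choose first $t_0$ and then $\eta$. The desired bound now follows by integrating
\begin{equation}\label{sup}
(\partial_t+\lambda_i\partial_y)|a_i|\lesssim\Big(1+\sum_{k\text{ adjacent to }i}|a_k|^2\Big)\max_l\sup_y|a_l| .
\end{equation}

(b) As long as the approximations stay below a fixed bound, they converge in $L^1$ by Gronwall's inequality. By transversality, as above, the integral of the error in $a_k$ along a characteristic of an adjacent wave then tends to $0$ uniformly. So the integrals of the coefficient in \eqref{sup} over intervals of length $\eta$ are at most $C\eta(1+\sup|a|^2)+o(1)$. This gives a bound that depends only on $a$, and a continuity argument completes the proof.
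\end{proof}

\subsection{A hyperbolic orbit}
The amplified wave will satisfy the equation
\begin{equation}\label{ode}
i\dot\varsigma=3|\varsigma|^2\varsigma+2\gamma(t)\bar\varsigma .
\end{equation}
If $\varsigma=\sqrt I\,e^{i\phi}$, this reads
\begin{equation}\label{polar}
\dot I=4I\operatorname{Im}(\gamma e^{-2i\phi}),\qquad\dot\phi=-3I-2\operatorname{Re}(\gamma e^{-2i\phi}).
\end{equation}
Given $A$ and $N$, put
$$
B=A^N,\quad\tau=A^{-1/2},\quad\mu=B^{-3},\quad G=2\tau^{-1}\log(AB).
$$
On $[-\mu,\tau+\mu]$ we have the explicit solution $\varsigma_0=\sqrt{I_0}\,e^{i\phi_0}$ given by
$$
I_0=B^2e^{G(t-\tau-\mu)},\qquad\dot\phi_0=-3I_0-G/2,\qquad\gamma_0=\tfrac14(1+i)Ge^{2i\phi_0}.
$$
The next lemma shows that this solution survives errors far larger than Gronwall's inequality would allow.

\begin{lemma}\label{lock}
There is an absolute $N\ge7$ such that the following holds for large $A$. Let $\gamma=\gamma_0(1+b)$, where $|b|\le3$ everywhere and $|b|\le A^3/B$ on $[\mu,\tau-\mu]$. Then \eqref{ode} has a solution on $[-\mu,\tau+\mu]$ with
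$$
|\varsigma|\le2B,\qquad|\varsigma(-\mu)|\le2/A,\qquad|\varsigma(\tau+\mu)|=B.
$$
It is a Lipschitz function of $\gamma$ in the supremum norm.
\end{lemma}

\begin{proof}
We may assume $1\le G\le A$. Let $H$ be a large absolute constant, and define $t_0$ by $I_0(t_0)=HG$. On $[t_0,\tau+\mu]$ put
$$
\omega=(6GI_0)^{1/2},\qquad z=\frac\omega{2G}\log\frac I{I_0},\qquad\psi=\phi-\phi_0,\qquad ds=\omega\,dt .
$$
Then \eqref{polar} becomes
$$
z_s=-\psi+F_1,\qquad\psi_s=-z+F_2 .
$$
For $|z|,|\psi|\le1$, the function $F=(F_1,F_2)$ satisfies $|F(0,0)|\lesssim|b|$, and its derivatives in $(z,\psi)$ are $O(|b|+|\psi|+G/\omega)$. Note that $G/\omega\le H^{-1/2}$.

We impose $z=0$ at both ends of the $s$-interval, whose length $S$ exceeds $1$. For the linear problem, solve for $z+\psi$ forward and for $z-\psi$ backward. The boundary conditions give a $2\times2$ system with determinant $1-e^{-2S}$. Hence
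$$
\sup(|z|+|\psi|)\lesssim\sup_{|J|=1}\int_J|F|\,ds .
$$
The interval $[\tau-\mu,\tau+\mu]$ has $s$-length $O(A/B^2)$, so $\int_J|b|\,ds\lesssim A^3/B$. The contraction principle now gives a solution with $|z|+|\psi|\lesssim A^3/B$, Lipschitz in $b$.

At $t_0$ we have $|\varsigma-\varsigma_0|\lesssim A^4/B$. We continue backward by Gronwall's inequality. While $|\varsigma-\varsigma_0|\le1$, the Lipschitz constant of \eqref{ode} is $O(I_0+G)$, and
$$
\int_{-\mu}^{t_0}(I_0+G)\,dt\lesssim H+\log(HGA^2)\lesssim\log A .
$$
The forcing $|\gamma-\gamma_0||\varsigma_0|$ has integral $O(A^5/B)$ on this interval. Thus $|\varsigma-\varsigma_0|\le A^{C_0}/B$ there, with $C_0$ independent of $N$. Since $|\varsigma_0(-\mu)|\le1/A$, any $N\ge\max(7,C_0+1)$ will do.
\end{proof}

\subsection{One compression}
Consider one quartet $\{\alpha,\beta\},\{\sigma,\sigma'\}$ with $V=g=0$. We use the frame in which $\sigma$ and $\sigma'$ are at rest, so that $\alpha$ and $\beta$ have velocities $v>0$ and $-v$. A given wave $\alpha$, the \emph{pump}, arrives from the left and crosses $y=0$ during $[0,\tau]$.

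A \emph{compression with parameters $(\eps,B,W)$} is a bounded solution with the following properties, where $\mu=W/v$.
\begin{itemize}
\item The waves $\sigma,\sigma'$ are supported in the stripe $0\le y\le W$. In this stripe $\alpha$ and $\beta$ vanish for $t\notin[-\mu,\tau+\mu]$.
\item For $t\le-\mu$, the waves $\beta,\sigma,\sigma'$ are bounded by $\eps$.
\item For $t\ge\tau+\mu$, we have $|\sigma|=|\sigma'|=B$ in the stripe, and $\sigma$ is independent of $y$ there.
\end{itemize}

\begin{lemma}\label{comp}
(a) Suppose that the pump is continuous and that $\int_0^\tau|\alpha(t,0)|\,dt\ge\tau+\eps^{-1}\log(2B/\eps)$. Then a compression exists for all sufficiently small $W$.

(b) Let $A$ be large and $\tau=A^{-1/2}$. Suppose that the pump is a constant of modulus $A$ on an interval of length $v\tau$, and zero elsewhere. Let it be accompanied by an inactive wave $\alpha'$ with the same modulus and velocity. Then a compression exists with $\eps=A^{-1/3}$, $B=A^N$ and $W=vB^{-3}$.
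\end{lemma}

\begin{proof}
We first take $\sigma'=\sigma$, and put $\alpha'=0$ in case (a). In the stripe,
\begin{equation}\label{pump}
\begin{aligned}
i(\partial_t+v\partial_y)\alpha&=(2\rho-|\alpha|^2)\alpha+2\sigma^2\bar\beta,\\
i(\partial_t-v\partial_y)\beta&=(2\rho-|\beta|^2)\beta+2\sigma^2\bar\alpha .
\end{aligned}
\end{equation}
Let $\Theta=2\int_{-\infty}^t(|\alpha|^2+|\alpha'|^2+|\beta|^2)\,dt'$. For each $y$, the function $\varsigma=e^{i\Theta}\sigma$ must solve \eqref{ode} with $\gamma=\alpha\beta e^{2i\Theta}$.

We treat $y$ as the evolution variable. On $y=0$ we prescribe the entering value $\alpha_0(t)$ and the \emph{outgoing} value $\beta_0(t)$, both supported in $[0,\tau]$. In $y<0$ the waves only rotate each other's phases. So $\alpha_0$ is determined by the pump and by $|\beta_0|$. The phase of $\beta_0$ remains free, and hence so does the phase of $\gamma(t,0)$.

In case (b), choose $\beta_0$ so that $\gamma(t,0)=\gamma_0(t)$ on $[0,\tau]$. Consider the bounded Borel pairs $(\alpha,\beta)$ on $\R\times[0,W]$ that vanish unless $-y/v\le t\le\tau+y/v$ and satisfy
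\begin{equation}\label{ball}
|\alpha(t,y)-\alpha_0(t-y/v)|+|\beta(t,y)-\beta_0(t+y/v)|\le CA/B .
\end{equation}
On $[0,\tau]$ the functions $\alpha_0,\beta_0$ have Lipschitz constant $O(AB^2)$. Hence $\alpha-\alpha_0(t)$ and $\beta-\beta_0(t)$ are $O(A/B)$ on $[\mu,\tau-\mu]$, and $\Theta(t,y)-\Theta(t,0)=O(A^2/B)$. Thus Lemma \ref{lock} applies for each $y$ and defines $\sigma(\cdot,y)$.

Insert this $\sigma$ in \eqref{pump} and integrate along characteristics from $y=0$. The right sides are $O(AB^2)$, and the crossing time is at most $B^{-3}$. So the resulting map preserves \eqref{ball}, for a suitable absolute $C$, and it preserves the support condition. It is a Lipschitz map of Volterra type in $y$, and therefore has a fixed point. The value of $\beta$ on $y=W$ defines the incoming wave. Its modulus is at most $G/A+CA/B\le A^{-1/3}$.

In case (a), take $|\beta_0|=\frac\eps2|\alpha_0|/(1+|\alpha_0|)$. Define $I,\phi$ on $y=0$ by $\dot I=4|\gamma|I$, $\dot\phi=-3I$ and $I(\tau)=B^2$. Choose the phase of $\beta_0$ so that $\gamma=i|\gamma|e^{2i\phi}$. Then $\beta_0$ is continuous and \eqref{polar} holds. Since $|\gamma|\ge\frac\eps2(|\alpha_0|-1)$, we have $I(0)^{1/2}\le\eps/2$. Now repeat the fixed point argument, defining $\varsigma(\cdot,y)$ by solving \eqref{ode} backward from the value at $\tau+\mu$ of this reference solution. As $W\to0$, all errors tend to $0$ uniformly.

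Finally, $(\sigma,\sigma')\mapsto(e^{i\theta(y)}\sigma,e^{-i\theta(y)}\sigma')$ is a symmetry of the quartet. We use it to make the final phase of $\sigma$ independent of $y$.
\end{proof}

\subsection{Repeated compression}
Suppose that $g$ vanishes for $|y|\ge h$, and that $f$ and $q$ have velocities $0$ and $10$. Without the other waves, \eqref{Tr} reduces in the strip $|y|\le h$ to
\begin{equation}\label{read}
\begin{aligned}
i\partial_tf&=(V+|f|^2+2|q|^2)f+gq,\\
i(\partial_t+10\partial_y)q&=(V+|q|^2+2|f|^2)q+\bar gf .
\end{aligned}
\end{equation}

\begin{deft}
A continuous pair $(V,g)$ is \emph{$(A,\eps)$-strong at time $t_*$} if the following holds. There is a continuous inflow $q(t,-h)$, bounded by $\eps$ and compactly supported in $(0,t_*)$, for which the solution of \eqref{read} with zero initial data satisfies $\int|f(t_*,y)|\,dy>Ah$.
\end{deft}

This condition is stable under small perturbations of $(V,g)$ in $L^1_tL^\infty_y$.

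\begin{prop}\label{casc}
For $\eps,\tau\in(0,1)$ there is $A=A(\eps,\tau)$ with the following property. Let $h<\tau/100$ and $t_*+10\tau\le1$. Let $(V,g)$ be smooth, $(A,\eps)$-strong at time $t_*$, and zero for $t\ge t_*$. Then, for all large $\nu$, there are velocities, a bounded solution of \eqref{Tr}, and numbers $B,W$ such that:

(i) $f(0)=0$ and $\sum_i\sup|a_i(0)|\lesssim\eps$.

(ii) For $t\le t_*$ and each $n$, the supports of $\sigma_{n-1}$, of $(\sigma_n,\sigma_n')$, and of $\beta_n$ are at positive distance from one another.

(iii) For $t\ge t_*+5\tau$, we have $|\sigma_\nu|=|\sigma_\nu'|=B\mathbf 1_J$ for a moving interval $J$ of length $W$. On $J$ the other waves vanish and $\sigma_\nu$ is independent of $y$.

(iv) $B^4W\ge B^{1/4}$, and $B\to\infty$ as $\nu\to\infty$.

\noindent All waves other than $q$ have speed at most $5h/\tau$ and lie in $|y|\le8h$ at time $t_*$. For two given pairs $(V,g)$ with the same $h$, the numbers $B,W$ can be chosen the same.
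\end{prop}

\begin{proof}
Put $B_n=B_1^{N^{n-1}}$, $\tau_1=\tau$ and $\tau_{n+1}=B_n^{-1/2}$. Choose $B_1$ so large that Lemma \ref{comp}(b) applies, $\sum B_n^{-1/3}\le\eps$, and $3\sum_{n\ge2}\tau_n\le\tau$. Define $A$ by
$$
A\tau/2=\tau+\eps^{-1}\log(2B_1/\eps).
$$
Let $W_0=2h$, let $W_1$ be small, and put
$$
v_n=W_{n-1}/\tau_n\quad(n\ge1),\qquad W_n=v_nB_n^{-3}\quad(n\ge2).
$$
Relative to $\sigma_{n-1}$, the waves $\sigma_n,\sigma_n'$ have velocity $-v_n$, and $\beta_n$ has velocity $-2v_n$.

Up to time $t_*$ we run \eqref{read}. Afterwards $q$ leaves to the right. At time $t_*+\tau$ we start the first compression, with pump $f$. Lemma \ref{comp}(a) applies because $v_1^{-1}\int|f|\,dy>A\tau/2$. For $n\ge2$, the $n$th compression uses the pump $\sigma_{n-1}$, with $\alpha'=\sigma'_{n-1}$, and is given by Lemma \ref{comp}(b). After the $n$th compression we wait for a time $\tau_n$. The whole process ends before $t_*+5\tau$.

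These pieces fit together. During the $n$th wait, $\sigma_{n-1}$, its companion, and $\beta_n$ move a distance at least $W_{n-1}/2$ away from $\sigma_n$. The next compression takes place within $2W_n$ of $\sigma_n$, so they do not disturb it. Until its own compression begins, $\sigma_n$ lies to the right of $\sigma_{n-1}$, and $\beta_n$ lies to the right of $\sigma_n$. Thus a waiting wave meets neither an active stripe nor a pump that has yet to enter such a stripe.

Outside the active regions all moduli are transported, so all phase shifts there are known. We choose the initial phases of $q,\beta_n,\sigma_n,\sigma_n'$ so that each wave enters its active region with the required values. This proves (i)--(iii) and the last two assertions.

Finally, $W_n\ge W_{n-1}B_n^{-3}$ and $N\ge7$ give
$$
B_\nu^4W_\nu\ge W_1B_\nu\prod_{n<\nu}B_n^{-3}\ge W_1B_\nu^{1/2}.
$$
Since $W_1$ does not depend on $\nu$, (iv) follows with $B=B_\nu$ and $W=W_\nu$.
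\end{proof}

Strong pairs will be produced by the following criterion.

\begin{lemma}\label{thin}
Let $(V_h,g_h)$ be continuous and uniformly bounded on $|y|\le h$. Suppose that, as $h\to0$, they converge uniformly on $|y|\le h/2$ to continuous functions $V_0(t),g_0(t)$. Suppose also that $g_0$ has compact support in $(0,t_*)$, and that $\eps(\int|g_0|\,dt-1)>A$. Then $(V_h,g_h)$ is $(A,\eps)$-strong at time $t_*$ for small $h$.
\end{lemma}

\begin{proof}
Define the inflow $q_0$ by
$$
q_0=\frac{i\eps\bar g_0e^{i\phi}}{1+|g_0|},\qquad r(t)=\int_0^t|g_0q_0|\,dt',\qquad\dot\phi=-(V_0+r^2+2|q_0|^2).
$$
By Gronwall's inequality, $f$ and $q$ are bounded uniformly in $h$. Since $q$ crosses the strip in time $O(h)$, we have $q=q_0+o(1)$ there. Hence $f=re^{i\phi}+o(1)$ on $|y|\le h/2$. It remains to note that $r(t_*)>A$.
\end{proof}

\section{Sources and Their Reproduction}

\subsection{Sources}
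Put
$$
t_j=1-2^{-j},\qquad\tau_j=(t_{j+1}-t_j)/10,\qquad\eps_j=2^{-j},\qquad A_j=A(\eps_j,\tau_j).
$$
We use two pairs of clusters, related by a quarter turn:
\begin{equation}\label{pairs}
(c,p)=\big((3,4),(-1,7)\big)\qquad\text{and}\qquad(c,p)=\big((4,-3),(7,1)\big).
\end{equation}
In both cases $p-c\perp c$ and $|p-c|=|c|=5$.

Let $\av$ denote the average over the closed geodesics of $\T$ parallel to $c$. It is a function of the signed distance $y$ from one chosen geodesic, with $y$ increasing in the direction $p-c$. For a solution $U$ of \eqref{S} and a vector $m_*\in\R^2$, define
\begin{equation}\label{Vg}
V=2\av\sum_k\mean|U_k|^2,\qquad
g=2\av\sum_{(m-m_*)\perp(p-c)}\hat U_c(m)\overline{\hat U_p(m)} .
\end{equation}
These are continuous functions of $(t,y)$. They depend continuously on $U$, uniformly in $m_*$.

\begin{deft}\label{source}
A \emph{source of order $j\ge1$} is a family $U^s$, $s\in[0,1]$, of solutions of \eqref{S} on $[0,1]$, in some orthonormal coordinates, with $U^0=0$. We require that, for some $m_*$ and some $h<\tau_j/100$, each pair in \eqref{pairs} has the following properties, with $V,g$ computed from $U^1$.

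(i) $U^s$ remains a solution when $U_p^s$ is multiplied by a constant $e^{i\theta}$. The two phases, one for each pair, may be varied independently.

(ii) $g$ vanishes for $h\le|y|\le50$, and for $t$ outside a compact subset of $(t_{j-1},t_j)$.

(iii) $(V,g)$ is $(A_j,\eps_j)$-strong at time $t_j$.

(iv) $\sup_X\mean|U^1_c(t,X)|^2>j$ for all $t\in[t_j,1]$.
\end{deft}

The parameter $s$ will allow us to cut a source off in space.

A source of order $1$ is easy to find, because its norm may be large. Take clusters $U_c,U_p$ that do not depend on $x$ and are supported in small squares meeting at $t=1/4$. Restrict $U_c$ to a strip $|y|\le h$ along its path, by a cutoff equal to $1$ on $|y|\le h/2$. Place the second pair far from the first. Only the terms \eqref{triv} occur, so the moduli are transported.

Each characteristic of $U_p$ crosses the line $y=0$ once. We can therefore match its phase there to that of $U_c$, in the limit $h\to0$. If $|U_c|$ is large, Lemma \ref{thin} gives (iii) for small $h$, with $m_*=0$. Multiplying the data by $s$ gives the family, and the other properties are clear.

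\begin{prop}\label{repro}
Let $U$ be a source of order $j$. Let $u_L$ realize the family obtained from $U$ by including the two phases of (i) as parameters. For all large $L$ there is a source $\tilde U$ of order $j+1$ such that:

(a) $\|\tilde U\|_{[0,t_i]}\le\|U\|_{[0,t_i]}+C\eps_j$ for $i\le j-1$, with $C$ absolute.

(b) At $s=1$ and $X=0$, we have $\tilde U_k=0$ for $k\ne0$, and $\tilde U_0$ is a member of the family $u_L$ with $s=1$.
\end{prop}

The rest of this section contains the proof. Write $t_*=t_j$, $\tau=\tau_j$ and $\eps=\eps_j$. The parameters are chosen in the following order:
\begin{enumerate}
\item the size $\delta$ of the packets;
\item the number $\nu$ of compressions;
\item smooth approximations and generic frequencies;
\item the new strip width $\tilde h$;
\item the scale $L$.
\end{enumerate}

\subsection{The geometry}
We take new axes $e_1=(3,4)/5$ and $e_2=(-4,3)/5$. The old source then provides one pair $(V,g)$ for the direction $e_1$, with $y$ measured along $e_2$, and one pair with the axes exchanged. The old slow variable $x/L$ will be called $Y$. It has period $P=5\Lambda$ along both new axes. From now on $X$, $\T$, $c$ and $p$ refer to the new coordinates.

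We describe the construction for the first pair in \eqref{pairs}. Put $t_b=t_*+6\tau$, $t_m=t_*+8\tau$, $k_1=(3,0)$ and $k_2=(0,4)$, so that $c=k_1+k_2$. Define moving squares by
\begin{gather*}
Q_k(t)=2k(t-t_b)+[-\delta,\delta]^2\qquad(k=0,k_1,k_2,c),\\
Q_p(t)=Q_c(t_m)+2p(t-t_m).
\end{gather*}
The first four squares collide near $t_b$, and the intersection of any three of them lies in the fourth. The square $Q_p$ meets only $Q_c$, near $t_m$. We call the clusters $k_1$ and $k_2$ the \emph{packets}.

For each packet $k$, consider its track $\bigcup_{0\le t\le t_*-2\delta}Q_k(t)$. Choose a continuous cutoff $\chi(X)\in[0,1]$ that equals $1$ within distance $\delta$ of the track and vanishes beyond distance $2\delta$. Its support is a \emph{patch}. The patches lie along the negative half-axes and belong to the cluster $k=0$. They will carry the old solution. For $\delta\ll\tau$, a patch meets no square except its own packet, and that packet has left by time $t_*$.

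For the second pair in \eqref{pairs}, rotate this picture by a quarter turn and translate it by $(\Lambda/2,\Lambda/2)$. Its packets again move along the axes, and the same arguments apply to it. Each picture has radius less than $20$, and its center is at distance $100$ from the geodesic traced by the cluster $c$ of the other. Condition \eqref{supp} holds for the whole configuration.

\subsection{The waves in a packet}
Fix $\delta>0$, small in terms of $U$ and $j$ only. The precise requirement appears in Section \ref{exact}.

Keep only the part of $g$ in $|y|\le h$. Replace each pair $(V,g)$ by a smooth pair that vanishes for $t\ge t_*$, is within $\delta$ of the original in $L^1([0,t_*];L^\infty)$, and still satisfies (ii) and (iii) of Definition \ref{source}. We can do this while increasing $\sup|V|$ and $\sup|g|$ by at most $1$. Apply Proposition \ref{casc} to both pairs. All waves stay in $|y|<50$, so we may regard them as $P$-periodic.

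We give each wave a \emph{carrier} $\kappa\in\R^2$, whose transverse coordinate is half its velocity. For the direction $e_1$, put $\kappa_f=\vartheta e_2$, $\kappa_q=\kappa_f+5e_2$, and
$$
\kappa_{\sigma_n}=\kappa_{\sigma_{n-1}}+d_n,\qquad
\kappa_{\sigma_n'}=\kappa_{\sigma_{n-1}}+r_nd_n^\perp,\qquad
\kappa_{\beta_n}=\kappa_{\sigma_{n-1}}+d_n+r_nd_n^\perp .
$$
The values $\vartheta=0$, $d_n=(v_n,-v_n)/2$, $r_n=-1$ give the velocities of Proposition \ref{casc}. For the direction $e_2$, exchange the coordinates.

Let $\F\subset\R$ be a countable field containing the coordinates of $m_*$ and of all frequencies $m$ in a sequence of polynomials converging to $U$. In the next subsection we perturb $\vartheta,d_n,r_n$ slightly, so that all these real parameters, for both packets together, become algebraically independent over $\F$. This has three consequences.
\begin{enumerate}
\item[(G1)] The only right triangles among the carriers of a packet lie within quartets.
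\item[(G2)] Let $d,d'$ be differences of carriers in the first and second packet, and let $r,r'\in\Q^2\setminus\{0\}$. If $r\cdot d+r'\cdot d'=0$, then each of $d,d'$ is $0$ or $\pm(\kappa_q-\kappa_f)$.
\item[(G3)] $\vartheta\notin\F$. For a wave other than $f$ and $q$, its transverse coordinate, $\vartheta$ and $1$ are linearly independent over $\F$.
\end{enumerate}

Indeed, each unwanted relation is a nonzero polynomial in the parameters. This is clear for (G2) and (G3). For (G1), add the rectangles one at a time. Each new vertex ranges over an open set, which settles the triangles with one new vertex. For two new vertices and an old vertex other than $\kappa_{\sigma_{n-1}}$, let $d_n\to0$ in a generic direction.

Finally, translate all carriers of each packet along that packet's own axis, so that the two waves $\sigma_\nu$ have the same carrier $\kappa_*$. This changes neither the velocities nor (G1)--(G3).

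\subsection{The collision}
We add three waves $z,\Psi,\Pi$ with carrier $\kappa_*$, in the clusters $0,c,p$ respectively. Every wave $a(t,X,Y)$ now has a cluster $k$ and a carrier $\kappa$. It is $P$-periodic in $Y$ and constant in $Y$ along the direction $k$. We let the waves evolve by
\begin{equation}\label{P}
i(\partial_t+2k\cdot\nabla_X+2\kappa\cdot\nabla_Y)a=\big\langle(2\rho-|a|^2)a+F\big\rangle_k .
\end{equation}
The average is taken in $Y$, and $\rho$ is the sum of all squared moduli. The term $F$ contains the quartets of each packet, and the new quartet formed by the two waves $\sigma_\nu$ and by $\{z,\Psi\}$. For the waves of a packet it also contains the terms with $V$ and $g$, which vanish for $t\ge t_*$. Before the collision, each packet thus solves \eqref{Tr} along its characteristics in $X$.

\smallskip
\noindent\emph{The problem on a line.}
The waves $z$ and $\Psi$ will occupy a thin strip about the line $X=rc/5$, $r\in\R$. We first restrict them to this line and omit their influence on the other waves. On the square of each packet, take the solution of Proposition \ref{casc}, multiplied by a phase that depends on the characteristic. When the packets overlap, each sees only the mean density of the other. This adds a phase that does not depend on $Y$.

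In the frame $Y-2\kappa_*t$, the two stripes $J$ are at rest and cross in a square of side $W$. Let $\mathcal C$ be the union of the closed lines of direction $(3,4)$ that cross this square from bottom to top. Let $\Sigma$ be the part of the square that lies in $\mathcal C$. The set $\mathcal C$ has relative area $W/P$, and each of its lines spends the same fraction $\varrho=W/(4P)$ of its length in $\Sigma$. Hence the ansatz
$$
z=z_0(t,r)\mathbf 1_\Sigma(Y),\qquad\Psi=\Psi_0(t,r)\mathbf 1_{\mathcal C}(Y)
$$
is exact. Where the packets overlap, it gives
$$
i\partial_tz_0=R_1z_0+2B^2e^{i\Phi}\overline{\Psi_0},\qquad
i(\partial_t+10\partial_r)\Psi_0=R_2\Psi_0+2\varrho B^2e^{i\Phi}\overline{z_0}.
$$
The real coefficients $R_1,R_2$ depend only on the moduli. Where the packets do not overlap, the coupling terms are absent.

Each characteristic of a packet crosses the line once, so the phase $\Phi(t,r)$ is at our disposal. We choose it as follows. First solve the linear system
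$$
\partial_t|z_0|=2B^2|\Psi_0|,\qquad(\partial_t+10\partial_r)|\Psi_0|=2\varrho B^2|z_0|,
$$
with right sides zero off the overlap. The data are $|z_0|=\eps$ on $|r|\le\delta$, and $|\Psi_0|=\eps\sqrt\varrho$ on $|r-10(t-t_b)|\le\delta$. Then define the arguments of $z_0$ and $\Psi_0$ by integrating $-R_1$ and $-R_2$. Finally put $\Phi=\arg z_0+\arg\Psi_0+\pi/2$.

The overlap contains the region $|r|\le\delta/2$, $|t-t_b|\le\delta/20$. Comparison with an $r$-independent solution on $[t_b-\delta/40,t_b]$ gives
$$
|\Psi_0|\ge\eps\sqrt\varrho\,\exp\big(\delta B^2\sqrt\varrho/20\big)\qquad\text{for }t\ge t_b,\ |r-10(t-t_b)|\le\delta/4 .
$$
Let $\Pi$ be independent of $Y$, with modulus $\eps$ on $Q_p$. Choose its phase to equal that of $\Psi_0$ when it crosses the line. Put $g_0(t)=2\av(\overline\Pi\,\mean_Y\Psi)$, the average being taken along the line. By Proposition \ref{casc}(iv),
\begin{equation}\label{gain}
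\int|g_0|\,dt\gtrsim\delta^2\eps^2W^{3/2}e^{\delta B^2\sqrt\varrho/20}\ge\delta^2\eps^2B^{-6}e^{c_0\delta B^{1/8}}
\end{equation}
with an absolute $c_0>0$. The right side tends to infinity with $\nu$. Fix $\nu$ so that
\begin{equation}\label{big}
\int|g_0|\,dt>1+A_{j+1}/\eps_{j+1}+2(j+1).
\end{equation}

\smallskip
\noindent\emph{Smoothing.}
Mollify the data for \eqref{Tr}, and then make the generic perturbation of the carriers. Let $a^s$ be the solution of \eqref{Tr} whose data are $s$ times the mollified data. By Lemma \ref{bony}, this is a continuous family of smooth solutions for $s\in[0,1]$.

On the characteristic of a packet labelled by $X_0\in[-\delta,\delta]^2$, use the solution $e^{i\phi(X_0)}a^{s\chi_0(X_0)}$. Here $\chi_0$ is a continuous cutoff approximating the indicator of the square, and $\phi$ is a continuous approximation of the phase chosen above. Approximate the data of $z,\Psi,\Pi$ as well, by functions that are continuous in $X$ and smooth in $Y$, and multiply them by $s$.

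At $s=1$, each of these successive approximations is bounded and converges in $L^1$, by Lemma \ref{bony}. In the problem on the line, only linear terms change the moduli of $z$ and $\Psi$. So these waves also stay bounded and converge in $L^1$. We may therefore keep \eqref{big}. We may also keep Proposition \ref{casc}(i) and (ii) for all $s$.

\smallskip
\noindent\emph{Thickening the line.}
Let $y$ now denote the signed distance of $X$ from the line. Extend the data of $z$ and $\Psi$ by a cutoff in $y/\tilde h$, equal to $1$ for $|y|\le\tilde h/2$ and to $0$ for $|y|\ge\tilde h$. Under \eqref{P} these two waves stay in the strip $|y|\le\tilde h$.

As long as the packets remain within $1$ of their unperturbed values, $z$ and $\Psi$ are bounded independently of $\tilde h$, by Gronwall's inequality. The packets and $\Pi$ cross the strip in time $O(\tilde h)$, so they are perturbed by only $O(\tilde h)$. By a continuity argument, \eqref{P} has a bounded solution on $[0,1]$ for small $\tilde h$ and all $s$. This solution is smooth in $Y$.

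On $|y|\le\tilde h/2$, the solution converges uniformly to the solution of the problem on the line as $\tilde h\to0$. By \eqref{big} and Lemma \ref{thin}, we can fix $\tilde h<\tau_{j+1}/100$ so that, at $s=1$, the pair
\begin{equation}\label{newpair}
\tilde V=2\av\mean_Y\rho,\qquad\tilde g=2\av(\overline\Pi\,\mean_Y\Psi)
\end{equation}
is $(A_{j+1},\eps_{j+1})$-strong at time $t_{j+1}$, and $\sup|\tilde g|>2(j+1)$. The inflow is supported near $t_m$. Note that $\Pi$ remains independent of $Y$, because it sees only the mean of $|\Psi|^2$.

\subsection{Passage to exact solutions}\label{exact}
We now define an approximate solution $Z^L$ of \eqref{S}. A wave $a$ with cluster $k$ and carrier $\kappa$ contributes to $Z_k^L$ the term
$$
a(t,X,x/L)\,\mathbf e_\kappa,\qquad\mathbf e_\kappa=e^{i(L\kappa\cdot x-L^2|\kappa|^2t)} .
$$

Consider a packet $k$ with direction $e_1$; the other direction is symmetric. Let $c^-,p^-$ be the corresponding clusters of the old source, so that $p^--c^-=5e_2$. Put
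$$
\omega_L=L^2(|\kappa_f|^2-|\kappa_q|^2)-|Lc^-+m_*|^2+|Lp^-+m_*|^2,\qquad
\theta(X)=\frac{\omega_L\,k\cdot X}{2|k|^2}.
$$
On the patch of this packet, let $Z^L_0(\cdot,X,\cdot)$ be the member of the family $u_L$ with old parameter $\chi(X)$ and with phase $\theta(X)$ on $p^-$. It vanishes where $\chi=0$.

Along a characteristic of the packet, $\theta=\theta_0+\omega_Lt$ with $\theta_0$ constant. We multiply the contribution of $q$ by $e^{i\theta_0}$. This does not affect the quartets, since $q$ belongs to none of them.

For $t\le t_*$ all quartets are inactive. So the moduli are transported, except that $f$ and $q$ may grow by the factor $e^{\sup|g|}$. It follows that
\begin{equation}\label{M}
\limsup_{L\to\infty}\|Z^L\|_{[0,t_*]}\le M,
\end{equation}
where $M$ depends only on $U$. In particular, \emph{$M$ is independent of $\delta$ and of all later choices}. Since $g=0$ on $[0,t_{j-1}]$, Lemma \ref{real}(a) also gives
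\begin{equation}\label{cheap}
\limsup_{L\to\infty}\|Z^L\|_{[0,t_i]}\le\|U\|_{[0,t_i]}+C\eps\qquad(i\le j-1).
\end{equation}
The four patches count only once here, because they lie in the same cluster and the supremum over $X$ is inside the norm.

\begin{lemma}\label{resid}
The residual of $Z^L$ based at $t_*$ satisfies
$$
\limsup_{L\to\infty}\|\cR Z^L\|_{[0,t_*]}\le C(M)\delta,\qquad\lim_{L\to\infty}\|\cR Z^L\|_{[t_*,1]}=0 .
$$
\end{lemma}

\begin{proof}
The profiles are smooth in $Y$, so we may expand them in Fourier series and argue term by term. The linear parts of \eqref{S} and \eqref{P} agree up to $O(L^{-2})$. There are four kinds of nonlinear terms.

\emph{Terms within a new cluster.} By (G1), the resonant terms are those in \eqref{P}. The others oscillate in the Duhamel integral with frequency comparable to $L^2$, and contribute $o(1)$.

\emph{Terms between new clusters.} The average in $\cN$ removes a term, up to $o(1)$, unless its carriers satisfy the linear relation $\Omega_2=0$. For the rectangle $0,k_1,c,k_2$, (G2) leaves only the quartet formed by the two waves $\sigma_\nu$ and $\{z,\Psi\}$.

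Among the terms \eqref{triv}, (G2) leaves the squared moduli, and the action of $f\bar q$ and its conjugate on $z$. These last terms vanish, because near $t_b$ the wave $q$ is supported in $y\ge50\tau$ and $f$ in $|y|\le\tau$. Each profile is constant along its own cluster direction, so the surviving averages are those in \eqref{P}.

\emph{The action of a packet on its patch.} The old solution solves \eqref{nls} exactly. Each point of a patch is covered by the packet for a time $O(\delta)$, and only before $t_*$. By \eqref{M}, the omitted term contributes $O(M^3\delta)$.

\emph{The action of a patch on its packet.} The interval $[t_*-2\delta,t_*]$ contributes at most $C(M)\delta$. Before that interval, the packet feels the potential $2\langle|u_L|^2\rangle_{e_1}$, with old parameter $1$ and phase $\theta_0+\omega_Lt$. By \eqref{appr}, we may replace $u_L$ by the image under $E_L$ of a polynomial close to $U$.

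For large $L$, the product of two monomials $(k,m,l)$ and $(k',m',l')$ survives the line average only if $k-k'$, $m-m'$ and $l-l'$ are all parallel to $e_2$. Put $\xi=L(k-k')+m-m'$. Let $\iota=1$ if $k'=p^-\ne k$, let $\iota=-1$ if $k=p^-\ne k'$, and let $\iota=0$ otherwise. Acting on a wave with carrier $\kappa$, this product oscillates in the Duhamel integral with frequency $\Omega+O(1)$, where
$$
\Omega=|L\kappa+\xi|^2-|L\kappa|^2-|Lk+m|^2+|Lk'+m'|^2-\iota\omega_L .
$$
This is a polynomial in $L$, and the term contributes $o(1)$ unless the polynomial is constant. Modulo $\F[L]$,
$$
\Omega\equiv L^2\big(2\kappa_2(k-k')_2+10\iota\vartheta\big)+2L\kappa_2(m-m')_2 .
$$
By (G3), a constant $\Omega$ requires $m=m'$ and $k-k'=-5\iota e_2$.

The terms with $\iota=0$ add up to the potential $V$ in \eqref{Vg}. If $\iota=1$, then $k=c^-$ and
$$
\Omega=-10L^2(\kappa-\kappa_q)_2+10L(m-m_*)_2 .
$$
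So the wave is $q$, and $(m-m_*)\perp(p^--c^-)$. The factor $e^{-i\theta_0}$ cancels the factor placed on $q$, and these terms add up to $gq\,\mathbf e_{\kappa_f}$. In the same way, the terms with $\iota=-1$ add up to $e^{i\theta_0}\bar gf\,\mathbf e_{\kappa_q}$. These are the terms with $V$ and $g$ in \eqref{P}. The smoothing of $(V,g)$ costs a further $C(M)\delta$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{repro}]
Let $\tilde U$ solve \eqref{S} with $\tilde U(t_*)=Z^L(t_*)$. We choose $\delta$, in terms of $M$ and $\eps$, so that Lemmas \ref{stab} and \ref{resid} give existence on $[0,t_*]$ and
$$
\|\tilde U-Z^L\|_{[0,t_*]}\le\eps
$$
for large $L$. This is the requirement on $\delta$ announced earlier. By \eqref{M}, it does not involve $\nu$. On $[t_*,1]$ the norm of $Z^L$ is large, but bounded as $L\to\infty$. Hence $\tilde U$ exists there too, and $\|\tilde U-Z^L\|_{[t_*,1]}\to0$.

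At $s=0$ only the patches remain, and then $\tilde U=Z^L$. We prolong the family by deforming $\chi$ linearly to $0$, and reparametrize it by $[0,1]$. Then $\tilde U^0=0$, and (a) follows from \eqref{cheap}.

By \eqref{supp}, the clusters of $\tilde U$ stay in their squares and patches. The cluster $c$, and the part of the cluster $0$ in $Q_0$, stay in the strip $|y|\le\tilde h$, since every term in their equations contains one of them. The cluster $p$ meets only $c$, so it enters only the terms \eqref{triv}. This gives (i) and (ii) of Definition \ref{source}.

Take $L\kappa_*$ as the new $m_*$. Since $\Psi$ is constant along $c$ and $\Pi$ is constant in $Y$, the pair \eqref{Vg} of $\tilde U$ converges to \eqref{newpair}, uniformly in the strip for $t\ge t_*$. This gives (iii) for large $L$.

We also obtain $|g|>2(j+1)$ at some time near $t_m$, while $\mean|\tilde U_p|^2\le1$. By the Cauchy--Schwarz inequality, $\mean|\tilde U_c|^2>j+1$ at some point at that time. From then on the cluster $c$ enters only the terms \eqref{triv}, so this value is transported. This gives (iv).

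Finally, there is a point $X$ with $\chi(X)=1$ that no square ever covers. At this point $\tilde U_0$ is exactly a member of the family $u_L$, and the other clusters vanish. Translating this point to $X=0$ gives (b).
\end{proof}

\section{Application to the Cauchy Problem}

\subsection{Proof of Theorem \ref{main}}
Start with a source $U^{(1)}$ of order $1$ and apply Proposition \ref{repro} repeatedly. At the $j$th step we choose a scale $L_j$ and obtain a source $U^{(j+1)}$. Let $u^{(j)}$ be the solution of \eqref{nls} singled out in Proposition \ref{repro}(b). It realizes $U^{(j)}$ at $s=1$, for some choice of the two phases.

By Lemma \ref{real}, we can choose $L_j$, and then a radius $R_j\ge R_{j-1}+1$, so that the following hold.
\begin{enumerate}
\item $\|u^{(j)}\|_{[0,t_i]}\le\|U^{(j)}\|_{[0,t_i]}+1$ for $i\le j$.
\item $|u^{(j)}-u^{(j-1)}|\le2^{-j}$ on $[0,1]\times B(0,R_{j-1})$, for $j\ge2$.
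\item For each $t\in[t_j,1]$, the average of $|u^{(j)}(t)|^2$ exceeds $j$ on some ball of radius at least $j$ contained in $B(0,R_j)$.
\end{enumerate}
Here (2) uses Proposition \ref{repro}(b) from the previous step, and (3) uses Definition \ref{source}(iv).

By (2), the solutions $u^{(j)}$ converge locally uniformly on $[0,1]\times\R^2$ to a continuous distributional solution $u$. Since $\sum\eps_j<\infty$, Proposition \ref{repro}(a) shows that $\sup_j\|U^{(j)}\|_{[0,t_i]}<\infty$ for each $i$. The operator $\square_\xi$ is convolution with an integrable kernel, so (1) and Fatou's lemma give
$$
\int\sup_{t\le t_i,\ x}|\square_\xi u(t,x)|\,d\xi<\infty\qquad\text{for every }i .
$$
By the equation, each $\square_\xi u$ is Lipschitz on $[0,t_i]$ with values in $L^\infty$, and satisfies Duhamel's formula. Dominated convergence shows that $u$ is a solution in $C([0,1);\M{\infty,1})$.

Finally, $|u-u^{(j)}|\le2^{-j}$ on $[0,1]\times B(0,R_j)$. By (3), for every $t\in[t_j,1)$ some unit ball carries mass $\gtrsim j$. \qed

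\subsection{Proof of Corollary \ref{dich}}
For $0<\lambda\le1$, the function $\lambda u(\lambda^2t,\lambda x)$ solves \eqref{nls} and blows up at time $\lambda^{-2}$. Each piece $(\square_\xi u(0))(\lambda\,\cdot)$ has its spectrum in a ball of bounded radius. Hence the new datum has norm $O(\lambda\|u(0)\|)$.

A function in $\M{\infty,1}(\R^2)$, extended to be constant in the remaining variables, belongs to $\M{\infty,1}(\R^d)$ with comparable norm. This proves (a). Part (b) follows from (a) and from \cite[Theorem 1.1]{Kl}, which was stated in the introduction. \qed

\begin{rem}
The scales $L_j$ grow at an uncontrolled rate, and the datum does not decay. The theorem therefore does not decide the planar problem for data with all derivatives bounded, or for data in $\M{p,1}$ with $p<\infty$. It does show that the $\M{\infty,1}$ norm of a smooth datum cannot control even the local mass of the solution. Indeed, by Lemma \ref{stab}, whose proof applies equally in $\M{\infty,1}$, the solutions starting from smooth frequency truncations of $u(0)$ converge to $u$ on every interval $[0,t_i]$.
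\end{rem}

\end{document}
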